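\documentclass{article}

\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\s{{\mathfrak s}}
\def\St{\operatorname{St}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Cyclic sliding of braids converges in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that iterated cyclic sliding takes every braid into its set of sliding circuits in a number of steps which is polynomial in both the length and the number of strands. The same holds for cycling and the ultra summit set. This answers a question of Birman, Gebhardt and Gonz\'alez-Meneses, and proves the convergence part of a conjecture of Gebhardt and Gonz\'alez-Meneses. That conjecture also asks for a polynomial bound on the length of the circuit. We show that such a bound holds for each fixed number of strands, but not uniformly. Nevertheless, membership in the set of sliding circuits can be decided in polynomial time.
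\end{abstract}

\section{Introduction}

Garside-theoretic algorithms for the conjugacy and reducibility problems in the braid group $B_n$ all begin by conjugating the given braid $x$ into a finite invariant subset of its conjugacy class. For the super summit set $SSS(x)$, this is known to take polynomial time \cite{BKL}. That set is too large for most purposes, and it has been superseded by the ultra summit set $USS(x)$ \cite{Ge} and the set of sliding circuits $SC(x)$ \cite{GG}. These consist of the elements of $SSS(x)$ which are periodic under \emph{cycling} $\mathbf c$ and under \emph{cyclic sliding} $\s$, respectively. They are reached by iterating these operations. The obvious bound for the number of iterations is the size of $SSS(x)$, which can be exponential.

Birman, Gebhardt and Gonz\'alez-Meneses \cite{BGG} asked for a polynomial bound in the case of cycling. For cyclic sliding, the conjecture of \cite{GG}, as stated in \cite[Conjecture 3.5]{GW}, is that the sequence $x,\s(x),\s^2(x),\dots$ has a repetition after a number of steps which is polynomial in $n$ and in the canonical length $\ell$ of $x$. The complexity bound for the Nielsen-Thurston algorithm of Gonz\'alez-Meneses and Wiest \cite{GW} is conditional on this conjecture.

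The closest known result is due to Calvez \cite{Ca}. If $x$ is pseudo-Anosov and has a rigid conjugate, then a number of slidings which is linear in $\ell$ suffices. The constant comes from the work of Masur and Minsky \cite{MM}, and its dependence on $n$ is not controlled. There are also polynomial-time geometric algorithms for the Nielsen-Thurston type \cite{BW,Ba} and for the invariant foliations \cite{MSTY}, but they give no information on cycling or sliding.

The aim of this paper is to settle the question for all braids, uniformly in $n$.

\medskip
{\bf Theorem~\ref{T:main}.} {\it There is a polynomial $T$ such that, for every $n$ and every $x\in B_n$ of canonical length $\ell$, one has $\s^t(x)\in SC(x)$ for all $t\geqslant T(n,\ell)$. If $x\in SSS(x)$, then also $\mathbf c^t(x)\in USS(x)$ for all $t\geqslant T(n,\ell)$.}
\medskip

To see a repetition one must enter a circuit and then go round it. The second half of the conjecture has a different answer.

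\medskip
{\bf Theorem~\ref{T:length}.} {\it Every sliding circuit in $B_n$ of canonical length $\ell\geqslant1$ has at most $C_n\ell^{(n-1)/2}$ elements, where $C_n$ depends only on $n$. On the other hand, for every $k$ there is a sliding circuit in $B_{3k+2}$, of canonical length $O(k\log k)$, with at least $k!$ elements.}
\medskip

So the conjecture, read literally, is true for each fixed $n$ and false uniformly in $n$. For the purpose of reaching $SC(x)$ the failure does no harm, since Theorem~\ref{T:main} tells us when to stop. Recall from \cite{GW} that $SC^{[m]}(x)$ is the set of conjugates of $x$ whose first $m$ powers all lie in sliding circuits.

\medskip
{\bf Corollary~\ref{C:algo}.} {\it The following can be done in time polynomial in the length of $x$ and in $n$ (and in $m$): computing an element of $USS(x)$, $SC(x)$ or $SC^{[m]}(x)$; deciding whether $x$ has a rigid conjugate, and finding one; deciding whether $x\in USS(x)$, and whether $x\in SC(x)$.}
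\medskip

In particular, Step 2 of the algorithm in \cite{GW} can be carried out in polynomial time unconditionally. We make no claim about its Step 4, which goes round a whole circuit. We also say nothing about the size of $SC(x)$, which can be exponential in $n$ \cite{Pr}. All our constants are effective, but we have not tried to compute the degree of $T$.

The proof writes the conjugating element after $k$ slidings as a greatest common divisor of braids $x^j\Delta^c$. We show that all these braids lie within polynomial distance of a grid $\Z^I\subset B_n$, which has one coordinate for each periodic component of $x$ and two for each pseudo-Anosov component. We then show that, once one coordinate is polynomially large, increasing it further has only a periodic effect on greatest common divisors. Both facts are proved by counting how curves wind, a method which goes back to \cite{Wi,GW}.

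The plan of the paper is as follows. Section~\ref{S:garside} contains the Garside theory and Section~\ref{S:winding} the topological tools. The grid is built in Section~\ref{S:grid}, and the periodicity statement is proved in Section~\ref{S:elementary}. Section~\ref{S:proof} deduces Theorem~\ref{T:main}, and Section~\ref{S:circuits} treats the length of circuits and the algorithms.


\section{Sliding, meets and round curves}\label{S:garside}

Throughout, a quantity is called \emph{bounded} if its absolute value is at most a universal polynomial in $n$ and in a length parameter $L$. We write $\mathrm{poly}(n)$ for a universal polynomial in $n$ alone.

\subsection{Sliding as a meet}

The prefix order $\preccurlyeq$ makes $B_n$ a lattice, with meet $\wedge$ and join $\vee$. The half twist $\Delta$ has length $\|\Delta\|=n(n-1)/2$. Put
$$d(H,K)=\min\{r\geqslant0\ ;\ H\Delta^{-r}\preccurlyeq K\preccurlyeq H\Delta^r\}.$$
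This metric is invariant under left multiplication, and under right multiplication by $\Delta$. An order-preserving map which commutes with right multiplication by $\Delta$ is $1$-Lipschitz. Also $d(\bigwedge H_i,\bigwedge K_i)\leqslant\max d(H_i,K_i)$.

Let $y$ have positive canonical length, and put $\iota(y)=y\Delta^{-\inf(y)}\wedge\Delta$. Cycling conjugates $y$ by $\iota(y)$, and cyclic sliding conjugates it by $\iota(y)\wedge\iota(y^{-1})$. Both operations preserve the super summit set. Sliding never increases the canonical length, and reaches the super summit set after at most $\ell(y)\|\Delta\|$ steps \cite{GG}. The braid $y$ is \emph{rigid} if $\iota(y)\wedge\iota(y^{-1})=1$.

Fix $x\in B_n$. A pair $g=(j,c)\in\Z^2$ acts on the lattice $B_n$ by the automorphism $gH=x^jH\Delta^c$. We write the composition of such pairs multiplicatively. For a finite set $S$ of pairs, let
\begin{equation}\label{E:F}
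F(H)=\bigwedge_{g\in S}gH,\qquad H_k=F^k(1)=\bigwedge_{a\in S^k}a1,
\end{equation}
where $S^k$ is the set of products of $k$ elements of $S$.

\begin{lemma}\label{L:meet}
Let $x\in SSS(x)$, with $p=\inf(x)<\sup(x)=q$. If $S=\{(1,-p),(-1,q),(0,1)\}$, then $\s^k(x)=H_k^{-1}xH_k$. If $S=\{(1,-p),(0,1)\}$, then $\mathbf c^k(x)=H_k^{-1}xH_k$.
\end{lemma}

\begin{proof}
If $y=H^{-1}xH\in SSS(x)$, then $H\iota(y)=xH\Delta^{-p}\wedge H\Delta$ and $H\iota(y^{-1})=x^{-1}H\Delta^q\wedge H\Delta$.
\end{proof}

\subsection{Round families}

Braids act on curves from the left, and $t_c$ is the positive Dehn twist along $c$. We say that $c$ is \emph{round at} $H$ if $H^{-1}(c)$ is isotopic to a geometric circle. For a family $\mathcal C$ of disjoint curves, $\St(\mathcal C)$ is the set of all $H$ at which every curve of $\mathcal C$ is round. The components of the complement of $\mathcal C$ are called \emph{regions}. For a region $Y$, let $n_Y$ be the number of its punctures and inner boundary curves. We shall use four known facts.

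\begin{itemize}
\item[(R1)] A curve $c$ is round if and only if $t_c$ is a positive braid \cite{CGGW}. Hence $\St(c)=\{H;\ H\preccurlyeq t_cH\}$.

\item[(R2)] Two elements of $\St(\mathcal C)$ differ by a cabled braid, which is determined by its components, one braid on $n_Y$ strands for each region $Y$. This identifies $\St(\mathcal C)$ with a product of lattices $A_Y\cong B_{n_Y}$. The order, meets and multiplication by $\Delta$ are computed factor by factor. A braid preserving $\mathcal C$ acts by permuting the factors and multiplying them on the left \cite{LL,GM}.

\item[(R3)] Let $\mathcal C$ be the canonical reduction system of $x$, which may be empty. Let $r_Y\leqslant n$ be the length of the $x$-orbit of $Y$. Then $x^{r_Y}$ acts on $A_Y$ by a braid $f_Y$ which is periodic or pseudo-Anosov. If a power of $x$ is trivial on both regions adjacent to a curve of $\mathcal C$, then it twists nontrivially along that curve \cite{BLM}.

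\item[(R4)] Every pseudo-Anosov braid has a power, of exponent at most $\|\Delta\|^3$, which is conjugate to a rigid braid. Powers of rigid braids are rigid, and rigid braids lie in their super summit sets \cite{BGG}.
\end{itemize}


\section{Winding numbers}\label{S:winding}

\subsection{Graded arcs}

We let braids act on $\C\setminus\{1,\dots,n\}$, and regard $\infty$ as one more puncture. A \emph{graded arc} is an embedded arc between punctures, with a continuous determination $\vartheta\in\R$ of its tangent direction. Angles are measured in units of $\pi$, in the direction of the positive half twist. A braid gives an isotopy of $\C$ starting at the identity, so it acts on graded arcs.

The \emph{index} of a transverse crossing of $\alpha$ with $\beta$ is $\lfloor\vartheta_\alpha-\vartheta_\beta\rfloor$. An \emph{essential crossing} is a pair of lifts of $\alpha$ and $\beta$ to the universal cover whose ends are linked, up to deck transformations. Its index is that of the crossing point when the arcs are in minimal position. It is unchanged by isotopy, and by applying a braid to both arcs \cite{KS}. For arbitrary transverse representatives, removing bigons shows that it is the index of one of the crossing points.

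Let $\gamma_0$ be the union of the segments $[i,i+1]$, with $\vartheta=0$. Let $\delta_0$ be the union of the vertical lines through the points $i+\frac12$, with $\vartheta=-\frac12$. Here $1\leqslant i<n$. The following is Wiest's theorem, with the labels of the curve diagram read on the vertical lines. It also follows from \cite{KS,BT}.

\begin{theorem}[\cite{Wi}]\label{T:wiest}
The least and the greatest index of an essential crossing of $H(\gamma_0)$ with $K(\delta_0)$ are $\inf(K^{-1}H)$ and $\sup(K^{-1}H)$.
\end{theorem}

\begin{lemma}\label{L:crude}
Let $d(H,K)\leqslant L$ and $\alpha,\beta\in\{\gamma_0,\delta_0\}$. Then $H(\alpha)$ and $K(\beta)$ have at most $2^t$ essential crossings, with $t$ bounded, and all their indices are bounded.
\end{lemma}

\begin{proof}
The braid $K^{-1}H$ is a product of $O(n^2L)$ Artin generators and their inverses. Each of these multiplies intersection numbers with a fixed triangulation by at most a constant. Each is represented by a diffeomorphism which changes all angles by at most a constant.
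\end{proof}

\subsection{Pseudo-Anosov components}\label{SS:flat}

Suppose a braid induces a pseudo-Anosov map $f$ on a region $Y$. Collapse each boundary curve of $Y$ to a puncture. We give $Y$ its singular flat metric, in which $f$ stretches horizontally by $\lambda>1$ and contracts vertically \cite{FLP}. Punctures and singularities are called \emph{vertices}, and other points are \emph{regular}. There are $O(n)$ prongs in total.

The completed universal cover of $Y$ is CAT(0). Every essential arc in $Y$ is represented by a geodesic, which is a concatenation of saddle connections. Two lifted geodesics with no common saddle connection meet in at most one point. If that point is regular, they are linked. If it is a vertex, then whether they are linked depends only on the order of their directions there.

\paragraph{Rectangles.} We use the following Markov partition. Take initial segments, of a common generic length, of all vertical separatrices at the vertices. Draw every horizontal separatrix until it meets these segments. Then prolong the vertical segments until they meet the horizontal ones. This cuts $Y$ into $N=O(n)$ rectangles, and every quadrant at a vertex is a corner of one of them. The union of the vertical sides is mapped into itself by $f$, and the union of the horizontal sides by $f^{-1}$.

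The transition matrix is primitive, so its $N^2$-th power is positive and $\lambda^{N^2}\geqslant2$. The widths and the heights form Perron-Frobenius eigenvectors. After rescaling the two directions, we may therefore assume that they all lie in $[\lambda^{-N},1]$.

Consider an arc between vertices, with no vertex in its interior. We call it \emph{shallow} if its slopes are everywhere less than $1$ in absolute value and its interior avoids the horizontal sides. It is then a concatenation of \emph{horizontal traverses} of rectangles. The image of a horizontal traverse under $f$ is a concatenation of horizontal traverses, one for each edge leaving its rectangle in the transition graph. \emph{Steep} arcs and \emph{vertical traverses} are defined symmetrically.

A horizontal and a vertical traverse of the same rectangle meet exactly once. They meet at a regular point unless they end at the same corner. A shallow and a steep arc form no bigon, even with a corner at a vertex. So their regular crossings correspond to those of the saddle connections isotopic to them.

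The next lemma is a relative of the bounded slope and forcing lemmas of \cite{MSTY}.

\begin{lemma}\label{L:shallow}
There are $Q_0\leqslant\mathrm{poly}(n)$ and, for each saddle connection $\sigma$, an integer $b(\sigma)$ with the following properties.
\begin{enumerate}
\item $\sigma$ is isotopic, relative to the vertices, to an arc $\sigma^*$ such that $f^j\sigma^*$ is shallow for $j\geqslant b(\sigma)+Q_0$ and steep for $j\leqslant b(\sigma)-Q_0$.
\item If $\sigma$ and $\sigma'$ have at most $2^t$ regular crossings, then $|b(\sigma)-b(\sigma')|\leqslant(t+1)\,\mathrm{poly}(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b=b(\sigma)$ so that the slope of $f^b\sigma$ has absolute value in $[\lambda^{-1},\lambda]$. We may assume $b=0$. The vertices have disjoint conical neighbourhoods of radius $\rho=\lambda^{-N}/3$. Let $\epsilon=\rho/(100\lambda)$. Whenever $\sigma$ passes within $\epsilon$ of a vertex, push it away by a bump supported in that neighbourhood. This changes its slopes by a factor of at most $2$. The resulting arc $\sigma^*$ meets the $\epsilon$-neighbourhoods of the vertices only in its two straight end segments.

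The horizontal sides form separatrix segments of length at most $2N$. Since $\lambda^{N^2}\geqslant2$, their images under $f^{-j}$ have length less than $\epsilon$ for $j\geqslant\mathrm{poly}(n)$. They then miss the interior of $\sigma^*$. The slopes of $f^j\sigma^*$ are at most $2\lambda^{1-2j}$, so $f^j\sigma^*$ is shallow. The steep case is symmetric.

For (2), let $j=b(\sigma)+Q_0+(t+3)N^2$. Then $f^j\sigma^*$ traverses every rectangle at least $2^{t+2}$ times. If $j\leqslant b(\sigma')-Q_0$, then $f^j\sigma'^*$ is steep, and there are more than $2^t$ regular crossings.
\end{proof}

We call the saddle connections $f^j\sigma$ in (1) shallow or steep, and we replace them by $f^j\sigma^*$ when counting traverses.

\paragraph{Levels.} On each rectangle choose a continuous determination $\psi$ of the direction of the horizontal foliation, as seen in the plane $\C$. We make $\psi$ continuous along a spanning tree of the adjacency graph. Every other adjacency closes up an embedded loop. By the Poincar\'e-Hopf formula, $\psi$ jumps by $O(n)$ there.

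A graded horizontal traverse has \emph{level} $k\in\Z$ if straightening it gives $\vartheta=\psi+k$. A graded vertical traverse has level $k$ if straightening it gives $\psi+k-1<\vartheta<\psi+k$. Two properties follow at once.
\begin{itemize}
\item The index of a regular crossing of a horizontal with a vertical traverse is the difference of their levels.
\item Every edge of the transition graph has an integer weight, which is added to the level when the braid is applied.
\end{itemize}


\section{A grid close to the powers of a braid}\label{S:grid}

In this section $d(1,x)\leqslant L$, and $\mathcal C$ is the canonical reduction system of $x$. The first two propositions are conjugator length estimates. For fixed $n$, estimates of this kind follow from \cite{MM,Ta}. The point here is the polynomial dependence on $n$.

\begin{proposition}\label{P:round}
There is $H\in\St(\mathcal C)$ with $d(1,H)$ bounded.
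\end{proposition}

\begin{proof}
Let $c\in\mathcal C$ be in minimal position with $\delta_0$. Let $\tilde c$ be a graded lift of $c$, and let $U$ generate its stabilizer in the deck group. Let $(\delta_i)$ be the lifts of $\delta_0$ crossing $\tilde c$, in order, with $\delta_{i+q}=U\delta_i$. Let $\nu_i$ be the index of $\tilde c$ with $\delta_i$, so that $|\nu_{i+1}-\nu_i|\leqslant1$. We claim that the differences between $\nu_1,\dots,\nu_q$ are bounded.

Any two embedded arcs across the strip between $\delta_i$ and $\delta_j$ turn by the same angle, up to $O(1)$. Hence, by Lemma~\ref{L:crude}:
\begin{itemize}
\item[$(*)$] if a lift of $x^k(\delta_0)$, with $|k|\leqslant\mathrm{poly}(n)$, is linked with both $\delta_i$ and $\delta_j$, then $\nu_i-\nu_j$ is bounded.
\end{itemize}
Take $r\leqslant\mathrm{poly}(n)$ such that $x^r$ preserves $c$ and, on each adjacent region, is either trivial or pseudo-Anosov fixing the prongs at $c$. Some lift $h$ of $x^r$ preserves $\tilde c$ and has translation number $0$ on the ends lying on one side of $\tilde c$. On the other side its translation number, measured in powers of $U$, is an integer $\tau$.

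If $\tau\ne0$, then some $U$-translate of $h^4\delta_1$ is linked with all of $\delta_1,\dots,\delta_q$, and $(*)$ proves the claim.

If $\tau=0$, then by (R3) $x^r$ is pseudo-Anosov on an adjacent region $Y$. The arcs of $\delta_0\cap Y$ fall into $O(n)$ parallel classes. So $\{1,\dots,q\}$ splits into $O(n)$ intervals, in each of which the $\delta_i$ run parallel through a lift of $Y$, along some arc $\sigma$. The arcs $x^{rk}(\sigma)$ are pairwise non-isotopic, and $Y$ contains only $O(n)$ disjoint non-isotopic arcs. Hence $\sigma$ crosses $x^{rk}(\sigma)$ essentially for some $k=O(n)$. So $(*)$ applies on each interval, and the claim follows.

By the claim, $c$ has a representative whose tangent angle varies by a bounded amount during one turn. The arcs of $t_c(\gamma_0)$ follow $\gamma_0$ and go once round $c$ at each crossing. They gain a full turn on entering $c$ and lose it on leaving. So their angles are bounded, and $d(1,t_c)$ is bounded by Theorem~\ref{T:wiest}.

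Now $t_c$ has a positive conjugate. By \cite{BKL}, one is reached after at most $\|\Delta\|\,d(1,t_c)$ cyclings. By (R1), $\St(c)$ therefore contains an element at bounded distance from $1$.

Again by (R1), $\St(c)$ is a sublattice which is stable under right multiplication by $\Delta$. Let $\pi_c(H)$ be its least element above $H$. Then $\pi_c$ is $1$-Lipschitz, and $d(1,\pi_c(1))$ is bounded. For $c'\in\mathcal C$, the map $\pi_c$ is order-preserving and commutes with $t_{c'}$, so it preserves $\St(c')$. Applying to $1$ all the maps $\pi_c$, $c\in\mathcal C$, one after another, gives $H$.
\end{proof}

\begin{proposition}\label{P:axis}
Let $f\in B_n$ be pseudo-Anosov, and suppose that $d(H,fH)\leqslant L$ and $d(K,fK)\leqslant L$. Then $d(K,f^jH\Delta^c)$ is bounded for some $j,c\in\Z$.
\end{proposition}

\begin{proof}
Let $\alpha$ be $H(\gamma_0)$ or $K(\delta_0)$. Its saddle connections do not cross one another. By Lemma~\ref{L:shallow} we can replace $H$ and $K$ by images under powers of $f$, so that the following hold for some $k\leqslant\mathrm{poly}(n)$.
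\begin{itemize}
\item Every saddle connection of $\alpha$ is shallow and traverses every rectangle.
\item Every saddle connection of $f^{-k}\alpha$ is steep and traverses every rectangle at least three times.
\end{itemize}

In each rectangle choose a traverse of $f^{-k}\alpha$ which does not end at a vertex. It crosses all traverses of $\alpha$ in that rectangle at regular points, with bounded index by Lemma~\ref{L:crude}. So the traverses of $\alpha$ in any one rectangle have levels in an interval of bounded length. Along a saddle connection, consecutive levels differ by $O(n)$, and every rectangle is visited. Hence \emph{all} traverses of $\alpha$ have levels in one interval of bounded length.

To recover an arc from the geodesic, we replace each passage through a vertex by a small circular arc around it. Along this circular arc, $\vartheta-\psi$ changes by $\pm2$ per full turn, always with the same sign, and fluctuates by $O(n^2)$ within a turn. So it stays within $O(n^2)$ of the interval between the levels of the two adjacent traverses.

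Thus $\vartheta-\psi$ is constant up to a bounded error, on $H(\gamma_0)$ and also on $K(\delta_0)$. The indices of all their crossings therefore lie in an interval of bounded length. By Theorem~\ref{T:wiest}, $K^{-1}H$ has bounded canonical length.
\end{proof}

We can now build the grid. Start from the element $H$ of Proposition~\ref{P:round}, and consider a region $Y$. The braid $f_Y$ moves the $Y$-coordinate of $H$ by a bounded distance. We choose exponents $m_Y\leqslant\mathrm{poly}(n)$, constant along $x$-orbits, as follows.

\paragraph{Periodic regions.} Choose $m_Y$ so that $f_Y^{m_Y}=\Delta_Y^{p_Y}$ with $p_Y$ even. Let $O_Y$ be the $Y$-coordinate of $H$. The grid in $A_Y$ is the image of $u\mapsto O_Y\Delta_Y^u$. It has one coordinate $i$. We put $\varepsilon_i=\Delta_Y^2$ and $\theta_i=p_Y/(r_Ym_Y)$.

\paragraph{Pseudo-Anosov regions.} By (R4) and Proposition~\ref{P:axis}, there is $O_Y\in A_Y$, at bounded distance from the $Y$-coordinate of $H$, such that $O_Y^{-1}f_Y^{m_Y}O_Y$ is rigid. Let $\Delta_Y^{p_Y}y_1\cdots y_{l_Y}$ be its left normal form. Doubling $m_Y$, we may assume that $p_Y$ and $l_Y$ are even. Extend the sequence $(y_j)$ periodically, and define $O(j)$ for $j\in\Z$ by $O(0)=O_Y$ and $O(j)=O(j-1)y_j$. The grid in $A_Y$ is the image of
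$$(u,v)\longmapsto O(v-u)\,\Delta_Y^u .$$
This map is order-preserving. It preserves meets because every pair $y_jy_{j+1}$ is left-weighted. The braid $f_Y^{m_Y}$ translates the grid by $(p_Y,p_Y+l_Y)$. To the two coordinates $i,i'$ we attach
$$\varepsilon_i=f_Y^{-m_Y}\Delta_Y^{p_Y+l_Y},\qquad\varepsilon_{i'}=f_Y^{m_Y}\Delta_Y^{-p_Y},\qquad
\theta_i=\frac{p_Y}{r_Ym_Y},\qquad\theta_{i'}=\frac{p_Y+l_Y}{r_Ym_Y}.$$

In both cases $\varepsilon_i$ translates the grid in the coordinate $i$ only, by the bounded positive amount $2$ or $l_Y$.

Let $I$ be the set of all coordinates. By (R2), the product of these grids is a meet-preserving map $u\mapsto[u]$ from $\Z^I$ to $\St(\mathcal C)$. Adding $1$ to all coordinates multiplies $[u]$ by $\Delta$ on the right. For $u\in\R^I$ we define $[u]$ by rounding down. For a pair $a=(j,c)$, let $\theta(a)\in\R^I$ have coordinates $j\theta_i+c$.

\begin{proposition}\label{P:grid}
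There is a bounded $R$ such that $d(a1,[\theta(a)])\leqslant R$ for all $a\in\Z^2$.
\end{proposition}

\begin{proof}
Since $d(1,[0])$ is bounded, it suffices to compare $x^j[0]$ with $[j\theta]$, one factor at a time. On $A_Y$, the braid $x^{r_Ym_Y}$ acts isometrically and translates the grid by exactly $r_Ym_Y\theta$. So we may assume $0\leqslant j<r_Ym_Y$. Then both points are at bounded distance from $O_Y$.
\end{proof}


\section{Powers of elementary braids}\label{S:elementary}

\begin{definition}
A positive braid $e$ is \emph{elementary} if it preserves a region $Y$ bounded by round curves, its component on $Y$ is $\Delta_Y^2$ or pseudo-Anosov, and all its other components are trivial. It may permute the holes of $Y$, and $Y$ may be the outermost region.
\end{definition}

\begin{proposition}\label{P:elementary}
There are a multiple $m$ of $n!$, depending only on $n$, and a bounded $Q$, with the following property. If $e$ is elementary with $\sup(e)\leqslant L$, and $X\succcurlyeq\Delta^{-L}$, then
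$$e^{k+m}X\wedge\Delta^L=e^kX\wedge\Delta^L\qquad\text{for all }k\geqslant Q.$$
\end{proposition}

We first isolate the combinatorial part of the proof.

\begin{lemma}\label{L:graph}
Consider a directed graph with $V$ vertices and integer edge weights, in which some vertices carry an integer initial weight or final weight. Suppose that every path from an initial to a final vertex has total weight at least $-2L$. Then the set of lengths of such paths of negative total weight is periodic beyond $(2LV)^2$, with period dividing $V!$.
\end{lemma}

\begin{proof}
Discard the vertices which lie on no such path. Let $\pi(v)$ be the least weight of a path from an initial vertex to $v$, counting the initial weight. It is finite by hypothesis. Modifying the weights by the potential $\pi$ preserves total weights. It makes initial and edge weights non-negative, and final weights at least $-2L$.

Along a path of negative total weight, the accumulated weight now stays in $\{0,\dots,2L-1\}$. Recording it gives an unweighted graph with at most $2LV$ vertices, whose strongly connected components have at most $V$ vertices each. The powers of a Boolean matrix of size $s$ are periodic from exponent $(s-1)^2+1$ on \cite{Sch}. The period is the least common multiple of the periods of the strongly connected components.
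\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:elementary}]
Since $e$ is positive, replacing $X$ by $X\wedge\Delta^L$ changes neither side. So it suffices to show, for $K$ and $X$ between $\Delta^{-L}$ and $\Delta^L$, that the truth of $K\preccurlyeq e^kX$ is $m$-periodic for $k\geqslant Q$.

Let $\gamma=X(\gamma_0)$ and $\delta=K(\delta_0)$. By Theorem~\ref{T:wiest}, $K\preccurlyeq e^kX$ fails exactly when $e^k\gamma$ and $\delta$ have an essential crossing of negative index. By the same theorem,
\begin{equation}\label{E:lower}
\text{for every $k\geqslant0$, all indices of $e^k\gamma$ with $\delta$ are at least $-2L$.}
\end{equation}

Put $\gamma$ and $\delta$ in minimal position with $\partial Y$. If the component of $e$ is pseudo-Anosov, represent their subarcs in $Y$ by geodesics. By Lemmas~\ref{L:crude} and~\ref{L:shallow}, the values of $b$ on all their saddle connections lie in an interval of bounded length. Applying the same power of $e$ to $\gamma$ and $\delta$ changes no index. So we may assume that the saddle connections of $\delta$ are steep, and that those of $e^k\gamma$ are shallow for $k\geqslant k_0$, with $k_0$ bounded. If the component is $\Delta_Y^2$, put $k_0=0$. From now on $k\geqslant k_0$.

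The lifts of $\partial Y$ cut the universal cover into tiles, which are arranged as a tree. A tile is \emph{moving} if it covers $Y$ and the component of $e$ is pseudo-Anosov. Otherwise it is \emph{still}. Two linked lifts must meet a common tile. So every essential crossing has one of four types.
\begin{itemize}
\item[(a)] The lifts have a single common tile, it is moving, and they cross at a regular point.
\item[(b)] They have a single common tile, it is moving, and they cross at a vertex.
\item[(c)] They have a single common tile, and it is still.
\item[(d)] They both cross some lift of a curve of $\partial Y$.
\end{itemize}

\emph{Type (a).} These are exactly the regular crossings of saddle connections. Give each horizontal traverse a state, consisting of its rectangle and the corners, if any, at which it ends in a vertex. There are $O(n)$ states. The states of the traverses in its image depend only on its own state, so we obtain a weighted graph.

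Use as initial weight of a state the least level of a traverse of $e^{k_0}\gamma$ in that state. Use as final weight minus the greatest level of a traverse of $\delta$ which meets traverses in that state at a regular point. The least index of type (a) is then the least total weight of a path of length $k-k_0$. By (\ref{E:lower}) and Lemma~\ref{L:graph}, the existence of a negative index of type (a) is periodic beyond a bounded value of $k$. The period depends only on $n$.

\medskip
A crossing of one of the other types is attached to a vertex, a still region or a curve of $\partial Y$. Choose $p\leqslant\mathrm{poly}(n)$ such that $e^p$ fixes this object, fixes the prongs at the corresponding vertex if there is one, and is trivial on the still regions involved. Write $k=k_1+pj$ with $k_0\leqslant k_1<k_0+p$. Below, $\tilde\gamma$ and $\tilde\delta$ denote lifts of $e^{k_1}\gamma$ and $\delta$. We claim that, beyond a bounded value of $j$, the least index of these crossings is a minimum of affine functions of $j$ with integer slopes.

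\emph{Type (b).} Let $h$ be the lift of $e^p$ fixing a lift of the vertex and its prongs. The pairs to be considered are $(h^j\tilde\gamma,\tilde\delta)$, where $\tilde\gamma$ and $\tilde\delta$ contain this vertex. The directions of $h^j\tilde\gamma$ stay in the same sectors of slope less than $1$, and those of $\tilde\delta$ lie outside these sectors. So their order does not depend on $j$, and neither does linking. Near the vertex, $h$ shifts gradings by a fixed integer. Hence the index is affine in $j$.

\emph{Type (c).} The same argument applies to the lift $h$ which is the identity on the tile. Linking depends only on where the two lifts leave the tile or end in it.

\emph{Type (d).} Let $\tilde c$ be a lift of the curve, and let $U$ generate its stabilizer. At least one adjacent tile is still. Call its side the first side, and let $h$ be the lift of $e^p$ which is the identity on it. There is an integer $\tau$ such that $U^{-\tau}h$ is the identity on the other tile, if it is still, or fixes its prongs at $\tilde c$, if it is moving. If both tiles are still, then $\tau\ne0$.

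For $\tilde\gamma$ and $\tilde\delta$ crossing $\tilde c$, consider the \emph{family} of pairs $(U^ih^j\tilde\gamma,\tilde\delta)$, $i\in\Z$. On each side of $\tilde c$, the end of $U^ih^j\tilde\gamma$ passes the end of $\tilde\delta$ at some threshold value of $i$. Call these thresholds $i_1(j)$ and $i_2(j)$. A pair is linked exactly when $i$ lies between them. The indices of the linked pairs form an arithmetic progression with difference $\pm2$, because consecutive crossings differ by a turn round a simple closed curve. At $j=0$ all indices are bounded, by Lemma~\ref{L:crude}. So $i_2(0)-i_1(0)$ is bounded, uniformly over all families.

Now consider $i_1(j)$ and $i_2(j)+\tau j$. On a moving side this quantity is constant, as in type (b). On a still side, the order of the two ends is decided inside the adjacent tile, except possibly for one value of $i$. For that value the two lifts run parallel to another lift $\tilde c'$ of $\partial Y$, and the order is decided beyond $\tilde c'$. So the quantity takes at most two consecutive values. There are now two cases.
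\begin{itemize}
\item If $\tau=0$, the tile beyond $\tilde c'$ is moving and $\tilde c'$ covers the same curve as $\tilde c$. The order beyond $\tilde c'$ is then constant too.
\item If $\tau\ne0$, the twisting along $\tilde c'$ is also nonzero. Beyond a bounded value of $j$, the two thresholds of every family at $\tilde c'$ differ by at least $2$, in the direction of that twisting. This fixes the order beyond $\tilde c'$.
\end{itemize}
So beyond a bounded value of $j$, both $i_1(j)$ and $i_2(j)+\tau j$ are constant, and the sign of $i_2(j)-i_1(j)$ no longer changes. If the family has linked pairs, the one next to $i_1$ has an index which is affine in $j$, as in type (c). The number of linked pairs is affine too. Hence both ends of the progression of indices are affine in $j$. This proves the claim.

\medskip
By (\ref{E:lower}), each of these affine functions has non-negative slope. If its slope is positive, it becomes non-negative within $2L$ further steps. So beyond a bounded value of $j$, the existence of a negative index of types (b)--(d) does not depend on $j$. We can take for $m$ the factorial of a suitable polynomial in $n$.
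\end{proof}


\section{Convergence}\label{S:proof}

We return to a braid $x$ with $d(1,x)\leqslant L$ and to its grid. Let $S$ be a set of at most three pairs $(j,c)$, with $|j|\leqslant1$ and $|c|\leqslant L$. Define $F$ and $H_k$ by (\ref{E:F}). Let $\mu\in\R^I$ be the coordinatewise minimum of the vectors $\theta(g)$, $g\in S$. The grid preserves meets, so Proposition~\ref{P:grid} gives
\begin{equation}\label{E:near}
d\big(aH_k,\,[\theta(a)+k\mu]\big)\leqslant R\qquad\text{for all }a\in\Z^2,\ k\geqslant0.
\end{equation}

Let $i$ be a coordinate belonging to the region $Y$. Since $n!$ divides $m$, the braid $\varepsilon_i^m$ is pure. Let $E_i\in B_n$ be the braid which acts on $A_Y$ by $\varepsilon_i^m$ and trivially on all other factors. It translates the grid in the coordinate $i$, by $s_i=2m$ or $s_i=ml_Y$. The $E_i$ commute with each other, and conjugation by $x$ permutes them as $x$ permutes the regions.

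\begin{lemma}\label{L:forget}
There is a bounded $Q'$ with the following property. Let $u\leqslant v$ in $\R^I$, and let $\eta$ be a product of non-negative powers of braids $E_i$ for which $v_i\geqslant u_i+Q'$. If $X\succcurlyeq[v]\Delta^{-R}$, then
$$\eta X\wedge[u]\Delta^R=X\wedge[u]\Delta^R .$$
\end{lemma}

\begin{proof}
Since $E_i[v]\succcurlyeq[v]$, the braid $E_iX$ again satisfies the hypothesis. So we may assume $\eta=E_i$. Conjugating, we may also assume $[u]=1$, so that $\mathcal C$ is round.

Let $e$ be the braid with component $\varepsilon_i$ on $Y$ and all other components trivial. It is elementary, with bounded supremum, and $e^m=E_i$. Let $Q$ be given by Proposition~\ref{P:elementary}, for a bounded length parameter exceeding $R$ and $\sup(e)$. The braid $e^Q$ is the grid point obtained from $[u]$ by increasing the coordinate $i$ by a bounded amount. So for a suitable bounded $Q'$ we have $e^Q\preccurlyeq[v]$, and hence $e^{-Q}X\succcurlyeq\Delta^{-R}$. Now apply the proposition to $e^{-Q}X$.
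\end{proof}

Let $M$ be the least common multiple of all the numbers $r_Ym_Ys_i$, where $i$ belongs to $Y$. Comparing components shows that $x^M=\prod E_i^{M\theta_i/s_i}$ and $\Delta^M=\prod E_i^{M/s_i}$. Put
$$\zeta=\prod_{i\in I}E_i^{M\mu_i/s_i},\qquad\eta_g=\prod_{i\in I}E_i^{M(\theta_i(g)-\mu_i)/s_i}\quad(g\in S).$$
All exponents are integers and are constant along $x$-orbits. So these braids commute with $x$. Moreover, $\zeta[u]=[u+M\mu]$, and $g^M$ acts as left multiplication by $\zeta\eta_g$.

The braid $\eta_g$ involves only the coordinates in $J_g=\{i;\ \theta_i(g)>\mu_i\}$, with positive exponents. The denominators of the $\theta_i$ are small, so
\begin{equation}\label{E:gap}
\theta_i(g)-\mu_i\geqslant1/\mathrm{poly}(n)\qquad\text{for }i\in J_g .
\end{equation}

Define the \emph{$g$-germ} of a braid $X$ to be the set
$$\Gamma_g(X)=\{K\in B_n;\ K\preccurlyeq\eta_g^jX\text{ for all large }j\}.$$
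It is invariant under $\eta_g$. It satisfies $\Gamma_g(X\wedge X')=\Gamma_g(X)\cap\Gamma_g(X')$, and $\Gamma_g(aX)=a\Gamma_g(X)$ for $a\in\Z^2$. The next lemma says that $F$ soon acts on the $g$-germ simply as $g$.

\begin{lemma}\label{L:germ}
Let $T_0=2R\|\Delta\|$ and $H'=H_{T_0}$. Then $\Gamma_g(F^kH')=\Gamma_g(g^kH')$ for all $g\in S$ and $k\geqslant0$.
\end{lemma}

\begin{proof}
Let $X_k=g^{-k}H_k$. We must show that $\Gamma_g(X_k)$ is constant for $k\geqslant T_0$. We have $X_{k+1}=\bigwedge_{g'\in S}g^{-1}g'X_k\preccurlyeq X_k$. So the germs decrease, and each is obtained from the previous one by the same rule. It therefore suffices to find $k\leqslant T_0$ with $\Gamma_g(X_k)=\Gamma_g(X_{k+1})$.

Put $P=[0]\Delta^R$. By (\ref{E:near}), $X_k$ is within distance $R$ of $[k(\mu-\theta(g))]$. The coordinates of this point are $0$ outside $J_g$ and negative on $J_g$. So $X_k\preccurlyeq P$. By Lemma~\ref{L:forget}, $\eta_g^jX_k\wedge P$ is independent of $j$ for large $j$. Call it $P_k$. The $P_k$ decrease, and they lie between $[0]\Delta^{-R}$ and $[0]\Delta^R$. Hence $P_k=P_{k+1}$ for some $k\leqslant T_0$.

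Finally, $P_k$ determines $\Gamma_g(X_k)$. Indeed, if $K\in\Gamma_g(X_k)$, then $\eta_g^{-j}K\preccurlyeq X_k\preccurlyeq P$ for some $j$. This element is again in the germ, so $\eta_g^{-j}K\preccurlyeq P_k$. Conversely, every $K$ with $\eta_g^{-j}K\preccurlyeq P_k$ for some $j$ lies in the germ.
\end{proof}

\begin{proposition}\label{P:periodic}
There is a bounded $T_1$ such that $H_{t+M}=\zeta H_t$ for all $t\geqslant T_0+T_1$.
\end{proposition}

\begin{proof}
By (\ref{E:gap}), there is a bounded $T_1$ with $\frac13T_1(\theta_i(g)-\mu_i)\geqslant Q'$ for all $g\in S$ and $i\in J_g$. Let $k\geqslant T_1$, and put $u=(T_0+k)\mu$ and $W_k=[u]\Delta^R$. By (\ref{E:near}), $F^kH'\preccurlyeq W_k$.

Every $a\in S^k$ is a product in which some $g\in S$ occurs at least $k/3$ times. The vector $v=\theta(a)+T_0\mu$ then satisfies $v\geqslant u$, and $v_i\geqslant u_i+Q'$ for $i\in J_g$. By (\ref{E:near}) and Lemma~\ref{L:forget},
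\begin{equation}\label{E:cap}
\eta_g^j\,aH'\wedge W_k=aH'\wedge W_k\qquad\text{for all }j\geqslant0 .
\end{equation}
So an element $K\preccurlyeq W_k$ satisfies $K\preccurlyeq aH'$ if and only if $K\in\Gamma_g(aH')$. The same holds with $g^k$ in place of $a$.

By Lemma~\ref{L:germ}, $\Gamma_g(aH')\supset\Gamma_g(F^kH')=\Gamma_g(g^kH')$. Hence $aH'\succcurlyeq g^kH'\wedge W_k$. Thus only the powers $g^k$ matter in the meet which defines $F^kH'$:
$$F^kH'=W_k\wedge\bigwedge_{g\in S}g^kH'\qquad(k\geqslant T_1).$$
Now $W_{k+M}=\zeta W_k$ and $g^{k+M}H'=\zeta\eta_gg^kH'$. Using (\ref{E:cap}) once more, we obtain
$$F^{k+M}H'=\zeta\Big(W_k\wedge\bigwedge_{g\in S}\eta_gg^kH'\Big)=\zeta F^kH'.\qedhere$$
\end{proof}

\begin{theorem}\label{T:main}
There is a polynomial $T$ such that, for every $n$ and every $x\in B_n$ of canonical length $\ell$, one has $\s^t(x)\in SC(x)$ for all $t\geqslant T(n,\ell)$. If $x\in SSS(x)$, then also $\mathbf c^t(x)\in USS(x)$ for all $t\geqslant T(n,\ell)$.
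\end{theorem}

\begin{proof}
After at most $\ell\|\Delta\|$ slidings we may assume $x\in SSS(x)$. Powers of $\Delta$ are fixed by both operations, so we may assume $\ell>0$. Both operations commute with multiplication by $\Delta^2$, so we may also assume $d(1,x)\leqslant L=\ell+1$.

Choose $S$ as in Lemma~\ref{L:meet}. Since $\zeta$ commutes with $x$, Proposition~\ref{P:periodic} gives $\s^{t+M}(x)=\s^t(x)$, respectively $\mathbf c^{t+M}(x)=\mathbf c^t(x)$, for all $t\geqslant T_0+T_1$.
\end{proof}


\section{The length of circuits, and algorithms}\label{S:circuits}

\begin{theorem}\label{T:length}
Every sliding circuit in $B_n$ of canonical length $\ell\geqslant1$ has at most $C_n\ell^{(n-1)/2}$ elements, where $C_n$ depends only on $n$. On the other hand, for every $k$ there is a sliding circuit in $B_{3k+2}$, of canonical length $O(k\log k)$, with at least $k!$ elements.
\end{theorem}

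\begin{proof}
The length of the circuit of $x$ divides $M$. Up to a factor bounded in terms of $n$, the number $M$ is at most the product of the $l_Y$ over the pseudo-Anosov regions. There are at most $(n-1)/2$ such regions, since $\sum_Y(n_Y-1)=n-1$ and each of them has $n_Y\geqslant3$. Proposition~\ref{P:grid}, applied to large powers of $x$, shows that $\inf(x)\leqslant\theta_i\leqslant\sup(x)$ for all $i$. Hence $l_Y\leqslant r_Ym_Y\ell$, and the upper bound follows.

For $r\geqslant2$, let $w_r\in B_3$ be the rigid braid with left normal form
$$(\sigma_2\sigma_1)\,\underbrace{(\sigma_1)\cdots(\sigma_1)}_{r-2}\,(\sigma_1\sigma_2).$$
Cycling permutes its factors cyclically. The period is exactly $r$, since $\sigma_2\sigma_1$ occurs once.

Let $r_1<\dots<r_k$ be the first $k$ primes, and let $\ell=r_k+1$. Let $x\in B_{3k+2}$ consist of $\sigma_1^\ell$ on the first two strands, followed by $w_{r_1},\dots,w_{r_k}$ on consecutive blocks of three strands. Its left normal form is computed block by block, and the last factor is $\sigma_1$. So $\iota(x^{-1})=\sigma_1^{-1}\Delta$. Also $\iota(x)=\sigma_1z$, where $z$ is the product of the first factors of the $w_{r_i}$. Therefore $\iota(x)\wedge\iota(x^{-1})=z$.

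Thus cyclic sliding fixes the first block and cycles each of the others. The same computation applies to the result. So $x$ lies in a circuit of length $r_1\cdots r_k\geqslant k!$.
\end{proof}

\begin{corollary}\label{C:algo}
The following can be done in time polynomial in the length of $x$ and in $n$ (and in $m$): computing an element of $USS(x)$, $SC(x)$ or $SC^{[m]}(x)$; deciding whether $x$ has a rigid conjugate, and finding one; deciding whether $x\in USS(x)$, and whether $x\in SC(x)$.
\end{corollary}

\begin{proof}
One sliding or cycling takes polynomial time. Theorem~\ref{T:main} therefore gives an element of $SC(x)$, and $SC(x)\subset USS(x)$ \cite{GG}. If $x$ has a rigid conjugate, then all elements of $SC(x)$ are rigid \cite{GG}, so it is enough to test this one.

For $SC^{[m]}(x)$ we follow \cite[Section 4]{GW}. It is shown there that if $y,\dots,y^{i-1}$ lie in sliding circuits, then they still do after the conjugation which slides $y^i$. For $i=1,\dots,m$ in turn, we perform $T(n,i\ell)$ such conjugations.

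For the membership problems, first check that $x\in SSS(x)$, and choose $S$ as in Lemma~\ref{L:meet}. Put $G(H)=\bigvee_{g\in S}g^{-1}H$. The set $\{H;\ H^{-1}xH\in SSS(x)\}$ is a sublattice which is stable under every $g^{\pm1}$. So $F$ and $G$ preserve it. On this set each of them multiplies $H$ by a simple braid or the inverse of one, computable in polynomial time.

We have $G(H)\preccurlyeq K$ if and only if $H\preccurlyeq F(K)$. It follows that $F^TG^TF^T=F^T$, where $T=T(n,\ell)$. We claim that $x$ is periodic under the operation if and only if $F^TG^T(1)=1$.

If this equality holds, then $x$ is the $T$-th iterate of an element of $SSS(x)$, so it is periodic by Theorem~\ref{T:main}. Conversely, if $x$ is periodic, then $F^k(1)=z$ for some $k\geqslant T$ and some $z$ commuting with $x$. Then $1=F^k(z^{-1})$ lies in the image of $F^T$, and so it is fixed by $F^TG^T$.
\end{proof}

\end{document}
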